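# Superheavy isotropic skeleta in every closed symplectic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed symplectic manifold contains a superheavy set that is a finite union of isotropic cells. This set is the skeleton of the complement of a Donaldson-type divisor, and no symplectomorphism displaces it. For a smooth ample divisor $D$ in a projective manifold $X$, we prove that the skeleton of $X\setminus D$ is superheavy whenever $K_X+D$ is nef, and we extend this to normal crossings divisors. Earlier results required $c_1$ to be a multiple of the symplectic class on $\pi_2$. We remove that assumption by measuring the same Floer trajectories with several symplectic forms.

## 1. Introduction

By work of Donaldson, Biran and Giroux [Do, Bi, Gi], a closed integral symplectic manifold is the union of a symplectic disc bundle over a hypersurface and an isotropic skeleton. Biran discovered that skeleta obstruct symplectic embeddings. A basic problem is to decide when they are non-displaceable or, more strongly, superheavy in the sense of Entov and Polterovich [EP].

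### Previous results

- Tonkonog and Varolgunes [TV] proved that skeleta are non-displaceable and $SH$-full when $c_1=0$. They predicted that this rigidity "should hold in many non-Calabi-Yau cases".
- Borman, Sheridan and Varolgunes [BSV] treated positively monotone manifolds under a degree condition, their Hypothesis A. Mak, Sun and Varolgunes [MSV] related these results to superheaviness.
- Sun proved heaviness in the aspherical case [Su1]. He proved superheaviness for smooth divisors in the negatively monotone and spherically Calabi–Yau cases [Su2].
- In monotone manifolds, Gathercole [Ga] allowed certain worse singularities, and Jo and Kang [JK] treated divisors of low degree using torsion coefficients.

All these results assume that $c_1$ is a multiple of $[\omega]$ on $\pi_2(M)$, so that the index of a capped orbit controls its action. To my knowledge the problem was open without this assumption, even for divisors of very large degree.

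### New results

Let $(M^{2n},\omega)$ be closed and connected. Write $c(\alpha,G)$ for the spectral invariant of a nonzero homology class $\alpha$ and a Hamiltonian $G:S^1\times M\to\mathbb R$. For autonomous $G$, put $\zeta(G)=\lim_{k\to\infty} c([M],kG)/k$. A compact set $K$ is *heavy* if $\zeta(G)\ge\min_KG$ for all such $G$, and *superheavy* if $\zeta(G)\le\max_KG$ for all such $G$.

**Theorem A.** *Let $(M,\omega)$ be any closed connected symplectic manifold, and let $\epsilon>0$. There is a normal crossings symplectic divisor $D$ and a Weinstein structure on $(M\setminus D,\omega)$ whose skeleton $L$, a compact finite union of isotropic cells, satisfies*
$$c([M],G)\le\int_0^1\max_LG_t\,dt+\epsilon\qquad\text{for every Hamiltonian }G.\tag{1}$$
*If $[\omega]$ is integral, one can take $D$ smooth of any sufficiently large degree $k$, and (1) holds with $\epsilon=n/k$.*

We write $d^cu=-du\circ J$.

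**Theorem B.** *Let $X$ be a smooth projective variety of dimension $n$, and let $D=\bigcup D_i$ be a simple normal crossings divisor with defining sections $s_i$. Choose $\kappa_i>0$ and Hermitian metrics such that $\theta=-\frac1{2\pi}\sum\kappa_i\,d^c\log|s_i|$ is a primitive of a Kähler form on $X$. Put $\kappa=\max\kappa_i$. If*
$$K_X+\sum_i(\kappa_i/\kappa)D_i\quad\text{is nef},$$
*then the skeleton of $(X\setminus D,\theta)$ satisfies (1) with $\epsilon=n\kappa$.*

For a smooth ample divisor, the hypothesis says that $K_X+D$ is nef. If $K_X$ is nef, it holds for every ample divisor with simple normal crossings support.

**Corollary.** *Let $L$ be a skeleton as in Theorem A or B.*

1. *$L$ is superheavy with respect to every nonzero idempotent of quantum homology.*
2. *$L$ meets its image under every symplectomorphism. It meets every heavy set, including every other such skeleton and every Lagrangian with nonzero Floer cohomology.*
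3. *$L$ is stably non-displaceable and $SH$-full.*
4. *The spectral norm satisfies $\gamma(\phi_G^1)\le\int_0^1(\max_LG_t-\min_LG_t)\,dt+2\epsilon$.*

Both theorems follow from one criterion. A **polarization** of $(M,\omega)$ consists of:

- an $\omega$-tame almost complex structure $J$;
- sections $s_1,\dots,s_m$ of Hermitian line bundles, with zero sets $D_i$ and $D=\bigcup D_i$;
- numbers $\kappa_i>0$ and a primitive $\theta$ of $\omega$ on $M\setminus D$.

Writing $z_i$ for $s_i$ in a local trivialization, we require:

**(P1)** At each point, the differentials of those $z_i$ that vanish there are $J$-linear and linearly independent over $\mathbb C$.

**(P2)** The form $\theta+\frac1{2\pi}\sum\kappa_i\,d\arg z_i$ extends smoothly across $D$.

Let $Z$ be the Liouville field, defined by $\iota_Z\omega=\theta$. Its flow $Z^t$ exists for $t\le0$, by Lemma 3.1. Put
$$M_a=Z^{\log a}(M\setminus D)\quad(0<a\le1),\qquad K_a=\bigcap_{a'>a}M_{a'}\quad(0\le a<1).$$
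The set $K_a$ is compact and has volume $a^n\operatorname{vol}(M)$. The **skeleton** is $L=K_0$.

Call a class in $H^2(M;\mathbb R)$ **$J$-nef** if, for every $\epsilon>0$, it has a representative $\sigma$ such that $\sigma+\epsilon\omega$ tames $J$.

**Theorem C.** *Fix a polarization, put $\kappa=\max\kappa_i$, and let $0<\tau\le\kappa$. Suppose that $[\omega]-\tau c_1(M)$ agrees on $\pi_2(M)$ with a $J$-nef class. Put $a=1-\tau/\kappa$. Then, for every nonzero $\alpha\in H_d(M)$ and every Hamiltonian $G$,*
$$c(\alpha,G)\le\int_0^1\max_{K_a}G_t\,dt+\frac{\tau d}{2}.$$
*In particular, if $[\omega]-\kappa c_1(M)$ is $J$-nef, then the skeleton satisfies (1) with $\epsilon=n\kappa$.*

The hypothesis with $\tau=\kappa$ is automatic in the Calabi–Yau and negatively monotone cases. In the positively monotone case it holds under Hypothesis A of [BSV]. We do not recover the more singular divisors of [Ga] or the torsion results of [JK].

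The value of $a$ cannot be lowered in general. For a hyperplane in $\mathbb{CP}^n$ we have $\kappa=1$, and we may take $\tau=1/(n+1)$. Then $K_a$ is the ball of capacity $n/(n+1)$, and every smaller concentric ball misses the heavy Clifford torus.

### Method

The key idea comes from Sun [Su3]. If two symplectic forms tame the same $J$ and give the same Hamiltonian vector field, then they have the same Floer trajectories, and these trajectories respect two action filtrations. Sun uses this to prove an invariance theorem on aspherical manifolds. Fukaya's trick and McLean's work [Mc2] are earlier relatives.

We choose the second form in the class $[\omega]+\epsilon_0^{-1}([\omega]-\tau c_1)$, with $\epsilon_0$ small. Its filtration gives the inequality $\tau c_1(A)\le\omega(A)$, up to a small error, for those recappings $A$ that occur in Floer theory. This inequality replaces monotonicity in the comparison of index and action used in [EP, Is, BSV, Su2].

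## 2. Several actions on one Floer trajectory

We use the conventions
$$\iota_{X_G}\omega=-dG,\qquad \mathcal A_G(x,v)=\int_0^1G_t(x(t))\,dt-\int v^*\omega,$$
where $v$ is a cap of the loop $x$. The Conley–Zehnder index $\mu_{CZ}$ equals $n$ at the maximum of a $C^2$-small Morse function.

The mean index $\Delta$ is continuous and satisfies $|\Delta-\mu_{CZ}|\le n$ [SZ]. The path $e^{-2\pi ikt}$ in $Sp(2)$ has $\Delta=2k$. Modulo $2$, the eigenvalues of the endpoint of a path leave only finitely many possible values of $\Delta$. Hence $\Delta$ is constant in any continuous family of paths whose endpoints have constant eigenvalues. Recapping by $A\in\pi_2(M)$ subtracts $\omega(A)$ from the action and $2c_1(A)$ from both indices.

We use the following standard facts; see [MS, Chapter 12] and, for general closed manifolds, [FOOO].

**(F1)** The invariant $c(\alpha,G)$ is monotone in $G$ and natural under symplectomorphisms. Adding a function $m(t)$ to $G$ adds $\int m$. Also $c(\alpha,0)=0$ for $0\ne\alpha\in H_*(M)$.

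**(F2)** Let $G$ be nondegenerate, let $J$ be tame, and let $0\neq\alpha\in H_d(M)$. There is a capped orbit of index $d-n$ and action at least $c(\alpha,G)$ that is the end of a possibly broken PSS trajectory.

Such a trajectory begins with a finite energy solution on $\mathbb R\times S^1$ of
$$\partial_su+J(\partial_tu-b(s)X_G)=0,\tag{2}$$
where $b$ is nondecreasing, $b=0$ for $s\le0$, and $b=1$ for $s\ge1$. This solution is followed by finitely many Floer cylinders, and $J$-holomorphic spheres may be attached. The whole configuration defines the cap.

Fact (F2) holds because $c(\alpha,G)$ is at most the largest action in the PSS cycle of $\alpha$, and an empty compactified moduli space contributes zero to that cycle.

For general $M$, spectral invariants are defined by virtual techniques over a field of characteristic zero. We use no property of the virtual counts beyond the one just stated, and we never compare counts for different forms. For semipositive $M$, the classical construction suffices. It replaces $J$ by an arbitrarily small domain-dependent perturbation, which does not affect our estimates. As in [Su3], we allow tame almost complex structures; compare [FHS, Remark 5.3].

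**Lemma 2.1.** *Let $H$ be autonomous and let $J$ be $\omega$-tame. Let $\sigma_1,\dots,\sigma_q$ be closed two-forms with $\iota_{X_H}\sigma_l=0$. Suppose that each $\omega+\sigma_l$ tames $J$ and has a rational cohomology class. For every $0\ne\alpha\in H_d(M)$ and $\eta>0$, there is a capped one-periodic orbit $\bar x=(x,v)$ of $H$ such that*
$$\mathcal A_H(\bar x)\ge c(\alpha,H)-\eta,\qquad \Delta(\bar x)\le d+\eta,$$
$$\mathcal A_H(\bar x)-\int v^*\sigma_l\le\max H+\eta\quad\text{for all }l.$$

*Proof.* The field $X_H$ is also the Hamiltonian vector field of $H$ for $\Omega_l=\omega+\sigma_l$. The corresponding action is $\mathcal A^l=\mathcal A_H-\int v^*\sigma_l$. A nondegenerate perturbation of $H$ no longer has the same vector field for all these forms, so we must control the resulting error along infinite cylinders.

The action spectrum of $\mathcal A^l$ has measure zero [Oh]. It is closed because $[\Omega_l]$ is rational. Choose a compact interval $I_l\subset(\max H,\max H+\eta/2)$ of positive length that is disjoint from it. There is $\delta>0$ such that every capped loop $\bar y$ satisfies
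$$\mathcal A^l(\bar y)\in I_l\ \Longrightarrow\ \|\dot y-X_H(y)\|_{L^2}\ge\delta.\tag{3}$$
Otherwise a sequence of such loops would converge in $W^{1,2}$ to an orbit. Since the periods of $\Omega_l$ are discrete, this orbit would have a cap with action in $I_l$.

Let $G$ be nondegenerate, with $\varrho=\|G-H\|_{C^2}$ small. Take a trajectory as in (F2), ending at $\bar x_G$. Along its first component, put
$$E(s)=b(s)\int_0^1H(u(s,t))\,dt-\int_{(-\infty,s]\times S^1}u^*\Omega_l.$$
Continue $E$ along the subsequent cylinders with $b=1$, ignoring the spheres for now. By (2) and tameness,
$$\begin{aligned}E'(s)&=b'\int_0^1H\,dt+\int_0^1\Omega_l(\partial_tu-bX_H,\partial_su)\,dt\\&\le b'\max H-c\|\partial_su\|_{L^2(S^1)}^2+Cb\varrho\,\|\partial_su\|_{L^2(S^1)},\end{aligned}\tag{4}$$
where $c,C>0$ do not depend on $G$.

It follows that $E(0)\le0$ and $E(1)\le\max H+C^2\varrho^2/(4c)$. For small $\varrho$, the value $E(1)$ therefore lies below $I_l$.

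From then on, $E$ equals $\mathcal A^l$. Whenever $E\in I_l$, equations (2) and (3) bound $\|\partial_su\|_{L^2(S^1)}$ below by a positive constant independent of small $\varrho$. Then (4) gives $E'<0$. So $E$ never crosses $I_l$. The spheres have positive $\Omega_l$-area, so including them lowers the final value. Hence
$$\mathcal A^l(\bar x_G)\le\max H+\eta/2\quad\text{for all }l.$$

We also have $\mathcal A_G(\bar x_G)\ge c(\alpha,G)$ and $\Delta(\bar x_G)\le d$. As $G\to H$, a subsequence of the loops $x_G$ converges in $C^1$ to an orbit $x$ of $H$. Cap $x$ by attaching a short cylinder to the cap of $x_G$. Passing from $\bar x_G$ to this capped orbit changes the actions and the mean index by $o(1)$, independently of the cap. Taking $G$ close enough to $H$ proves the lemma. ∎

## 3. Geometry near the divisor

Fix a polarization. Choose a $J$-invariant metric for which the conormal bundles of distinct $D_i$ are orthogonal where they meet. Such metrics exist locally by (P1), and their dual metrics can be glued by a partition of unity. Scale the metric so that $\omega(v,Jv)\ge|v|^2$. Norms in Sections 3 and 4 refer to this metric.

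Along $D_j$, let $P_j^0$ be the orthogonal projection onto $(TD_j)^\perp$. It is $J$-linear. For $i\ne j$, its image lies in $TD_i$ along $D_i\cap D_j$.

### 3.1 The Liouville flow

Put $\varphi=-\frac1{2\pi}\sum\kappa_i\log|s_i|$. By (P1) we have $\bar\partial z_i=O(|z_i|)$, so (P2) shows that $\theta-d^c\varphi$ is bounded. Transversality gives $|d\varphi|\ge c/\min_i|s_i|$ near $D$. In particular, $|d\varphi|/\varphi\to\infty$ at $D$.

**Lemma 3.1.** *For each $C_1$ there is $B_0>0$ with the following property. Suppose that a one-form $\theta'$ on $M\setminus D$ satisfies*
$$|\theta'-\theta|\le C_1,\qquad |d\theta'|\le C_1,\qquad d\theta'(v,Jv)\ge\tfrac12|v|^2.$$
*Then, for $B\ge B_0$, every backward trajectory of its Liouville field $Z'$ enters $\{\varphi\le B\}$ within time $1/B$ and stays there.*

*Proof.* We have $\theta'(JZ')\ge\frac12|Z'|^2$ and $d^c\varphi(JZ')=d\varphi(Z')$. Thus $d\varphi(Z')\ge\frac12|Z'|^2-C|Z'|$. Also $C_1|Z'|\ge|\theta'|\ge|d\varphi|-C$. Hence $d\varphi(Z')\ge\varphi^2$ on $\{\varphi\ge B_0\}$ for some $B_0$ depending only on $C_1$. In this region, $1/\varphi$ increases at rate at least $1$ along backward trajectories. ∎

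Taking $\theta'=\theta$ shows that the closure of $M_a$ is a compact subset of $M_{a'}$ whenever $a<a'$. So $K_a$ is compact, and each of its neighbourhoods contains some $M_{a'}$ with $a'>a$.

### 3.2 Commuting rotations

Commuting rotations near a normal crossings divisor are a standard tool [Mc1]. We need them to be nearly $J$-holomorphic, so we give a construction.

Given circle actions $f^i$ near the $D_i$, call a tensor **symmetric** if, for each $i$, it is $f^i$-invariant near $D_i$. Write $r_j$ for the distance to $D_j$ in an auxiliary symmetric metric. We use cutoffs $\chi:[0,\infty)\to[0,1]$ satisfying
$$\chi=1\text{ near }0,\qquad\chi=0\text{ on }[\delta,\infty),\qquad|r\chi'(r)|\le\delta.\tag{5}$$
They exist for every $\delta>0$, because $\int_0^\delta dr/r$ diverges.

Let $\bar T$ be the average of a tensor $T$ under $f^j$. Then $T+\chi(r_j)(\bar T-T)$ is $f^j$-invariant near $D_j$. We call this operation *averaging near $D_j$*. For small $\delta$, it preserves $f^i$-invariance near $D_i$, provided that $f^i$ commutes with $f^j$ and preserves $r_j$ near $D_i\cap D_j$.

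**Lemma 3.2.** *For every $\epsilon>0$ there are $\mathbb R/\mathbb Z$-actions $f^j_t$ near the $D_j$, with generators $\xi_j$, and a symmetric metric, such that:*

*(a) The action $f^j$ is fibrewise rotation in a tubular neighbourhood of $D_j$. Locally $z_l\circ f_t^j=u\,z_l$, where $u$ is smooth, nowhere zero, and equal to $e^{2\pi i\delta_{jl}t}$ on $D_j$.*

*(b) The actions $f^i$ and $f^j$ commute near $D_i\cap D_j$.*

*(c) Along $D_j$ we have $df_t^j=1-P_j+P_je^{2\pi tJ}$, where $P_j$ is a projection with kernel $TD_j$ and $|P_j-P_j^0|<\epsilon$.*

*Proof.* Suppose that $f^1,\dots,f^{j-1}$ have been constructed, together with a metric symmetric for them. Consider vector fields $W$ near $D_j$ satisfying
$$W|_{D_j}=0,\qquad Wz_l=(\delta_{jl}+h_l)z_l\quad\text{for all }l,\tag{6}$$
where the $h_l$ are smooth complex functions vanishing on $D_j$. This condition is independent of the trivializations. It is preserved by partitions of unity and, by (a), by the earlier actions. The linearization $P$ of such a field is a projection with kernel $TD_j$. For $i\ne j$, its image lies in $TD_i$ along $D_i\cap D_j$.

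Near $p\in D_j$, complete the $z_l$ vanishing at $p$ to a coordinate system, using functions whose differentials annihilate $\operatorname{im}P_j^0(p)$. The Euler field in the variable $z_j$ satisfies (6) and has $P(p)=P_j^0(p)$. A fine partition of unity gives a field $W$ with $|P-P_j^0|<\epsilon/2$.

Average $W$ near $D_1,\dots,D_{j-1}$ in turn. Along $D_i\cap D_j$, the map $df_t^i$ fixes the image of $P$ pointwise and preserves its kernel, so it commutes with $P$. Therefore, if the cutoffs have small enough support, the linearization $P_j$ of the averaged field satisfies $|P_j-P_j^0|<\epsilon$.

A vector field that vanishes on a submanifold, and whose linearization induces the identity on the normal bundle, is the Euler field of a unique germ of tubular neighbourhood [BLM]. Let $\Psi$ be this tubular neighbourhood for $W$. The normal bundle $TM/TD_j$ is a complex line bundle, so we can put
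$$f_t^j=\Psi\circ e^{2\pi it}\circ\Psi^{-1}.$$
This gives (c).

Integrating (6) along the ray through a normal vector $v$ at $p$ gives
$$z_j(\Psi v)=Q_j(v)\,dz_j(v),\qquad z_l(\Psi v)=Q_l(v)\,z_l(p)\quad(l\ne j),$$
where $Q_l(v)=\exp\int_0^1h_l(\Psi(rv))\,dr/r$. These functions are smooth and equal $1$ on the zero section. This proves (a).

Near $D_i\cap D_j$, an earlier action $f^i$ preserves $W$. By (a), it acts complex linearly on the normal bundle of $D_j$. Uniqueness makes $\Psi$ equivariant there, which proves (b). Finally, average the auxiliary metric near $D_j$ to continue the induction. ∎

**Lemma 3.3.** *Fix actions as in Lemma 3.2, with $\epsilon$ sufficiently small. There is $C_1$ such that every neighbourhood of $D$ contains the support of a smooth one-form $\beta$ on $M$ for which $\theta_1=\theta+\beta$ is symmetric and $\omega_1=\omega+d\beta$ satisfies*
$$|\beta|\le C_1,\qquad|\omega_1|\le2\sup|\omega|,\qquad\omega_1(v,Jv)\ge\tfrac12|v|^2.$$

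*Proof.* Treat $j=1,\dots,m$ in turn, using the same small $\delta$ in (5). Let $\theta'$ be the primitive obtained so far, and put $\omega'=d\theta'$. Bars denote averages under $f^j$.

By (P2) and Lemma 3.2(a), the form $\nu=\bar\theta'-\theta'$ is smooth near $D_j$ and pulls back to zero on $D_j$. The homotopy formula along normal geodesics of the symmetric metric gives
$$\nu=du+\nu',\qquad|u|\le Cr_j\sup|\nu|,\qquad|\nu'|\le Cr_j\sup|d\nu|.$$
Writing $\chi=\chi(r_j)$, replace $\theta'$ by $\theta'+\chi\nu+u\,d\chi$. This equals $\bar\theta'$ near $D_j$. It retains the earlier invariances, because the construction is equivariant. Inductively, the correction is bounded independently of $\delta$.

The new two-form is
$$(1-\chi)\omega'+\chi\bar\omega'+d\chi\wedge\nu'.$$
The last term tends uniformly to zero with $\delta$, by (5). By Lemma 3.2(c), the maps $df_t^j$ near $D_j$ are $J$-linear isometries up to $O(\epsilon)$.

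So, for small $\delta$, each step worsens the bound on $|\omega'|$ and the taming constant by at most $C'\epsilon$, where $C'$ depends only on $\sup|\omega|$. After $m$ steps the stated bounds hold. ∎

**Lemma 3.4.** *For sufficiently small $\epsilon$, there is a smooth map $R:M\to M$, homotopic to the identity, such that $dR(\xi_j)=0$ near $D_j$ for every $j$, and*
$$|dR|\le2,\qquad|dR\circ J-J\circ dR|\le C_0\epsilon.$$
*The constant $C_0$ depends only on $m$.*

*Proof.* The normal space to $D_j$ for the symmetric metric is $\operatorname{im}P_j$. Using the normal exponential map of that metric, set
$$R_j(\exp v)=\exp\big((1-\chi(r_j))v\big),$$
and extend by the identity. In tubular coordinates, (5) gives $dR_j=1-\chi P_j+O(\delta)$. The map $1-\chi P_j^0$ is $J$-linear and has norm at most $1$. So, for small $\delta$,
$$|dR_j|\le1+2\epsilon,\qquad|dR_j\circ J-J\circ dR_j|\le4\epsilon.$$

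Each $R_j$ preserves every $D_i$ and commutes with $f^i$ near $D_i$. Moreover $R_j\circ f_t^j=R_j$ near $D_j$. Hence $R=R_1\circ\dots\circ R_m$ satisfies $R\circ f^j_t=R$ near $D_j$ and has the required bounds. ∎

## 4. Proof of Theorem C

Fix $G$ and a smooth function $m(t)>\max_{K_a}G_t$. Choose $a_3\in(a,1)$ such that $G_t<m(t)$ on $M_{a_3}$. Choose $N>0$ such that $G_t-m(t)\le N$ everywhere. Fix
$$a<a_0<a_1<a_2<a_3,\qquad\lambda=\frac{2N}{a_2-a_1}.$$

For each $\epsilon_0>0$, we will construct an autonomous Hamiltonian $H'$ such that
$$H'\ge0,\qquad H'\ge N\text{ outside }M_{a_3},\qquad c(\alpha,H')\le\frac{\tau d}2+\epsilon_0\lambda.\tag{7}$$
Then $G_t\le m(t)+H'$. The theorem follows from (F1), by letting $\epsilon_0\to0$ and then letting $m(t)$ decrease to $\max_{K_a}G_t$.

### Step 1. The auxiliary forms

Let $\mathfrak n$ be the $J$-nef class in the hypothesis. It has a representative $\sigma$ with
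$$\sigma(v,Jv)>-\frac{\epsilon_0a_0}{32}|v|^2\qquad(v\ne0).$$
This condition is open. So there are closed forms $\sigma_1,\dots,\sigma_q$ satisfying it such that each $[\omega]+[\sigma_l]/\epsilon_0$ is rational and $\mathfrak n$ is a convex combination of the $[\sigma_l]$.

Apply Lemmas 3.2 and 3.4. We have
$$(R^*\sigma_l)(v,Jv)=\sigma_l(dR\,v,J\,dR\,v)+O(\epsilon)|v|^2,$$
with a constant depending only on $m$ and the $\sigma_l$. We can therefore fix $\epsilon$ so small that
$$(R^*\sigma_l)(v,Jv)>-\frac{\epsilon_0a_0}4|v|^2\qquad(v\ne0).\tag{8}$$

### Step 2. A symmetric primitive

The actions are now fixed. Let $B_0$ be the constant of Lemma 3.1 for the bounds in Lemma 3.3. Choose $B\ge B_0$ with $1/B\le\log(a_3/a_2)$.

Take $\theta_1$ from Lemma 3.3 with $\theta_1=\theta$ near $\{\varphi\le B\}$, and let $Z_1$ be its Liouville field. All forms on the segment from $\omega$ to $\omega_1$ tame $J$. Moser's argument gives a diffeomorphism $\psi$, isotopic to the identity and equal to it on $\{\varphi\le B\}$, with $\psi^*\omega=\omega_1$.

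The map $Z_1^{\log(a_2/a_3)}$ sends $M\setminus D$ into $\{\varphi\le B\}$. This set is backward invariant, and $Z_1=Z$ on it. Hence
$$\psi\big(Z_1^{\log a_2}(M\setminus D)\big)\subset M_{a_3}.\tag{9}$$

By (P2) and Lemma 3.2(a), the function $\kappa_j+\theta_1(\xi_j)$ is smooth near $D_j$ and vanishes on $D_j$. Since $\theta_1$ is invariant, this function is an $\omega_1$-Hamiltonian for $\xi_j$. Its Hessian on $\operatorname{im}P_j$ is $2\pi\omega_1(v,P_jJv)$, which is positive because $\epsilon$ is small. So we can choose smooth functions $y_j:M\to[0,1]$ with
$$y_j=-\theta_1(\xi_j)/\kappa_j\ \text{ near }D_j,\qquad y_j^{-1}(1)=D_j.$$

Averaging $\varphi$ gives a symmetric function $\varphi_1$. By Lemma 3.2(a), the difference $\varphi_1-\varphi$ is smooth on $M$. Thus $\theta_1-d^c\varphi_1$ is bounded.

For each nonempty $I\subset\{1,\dots,m\}$, choose a thin tube $V_I$ around $D_I=\bigcap_{j\in I}D_j$, using the symmetric metric. The torus $T^I$ generated by the $\xi_j$, $j\in I$, acts linearly on its fibres. The $j$th circle rotates the summand $\operatorname{im}P_j$ and fixes the other summands.

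We take $V_I$ so thin that $T^I$ preserves $\theta_1$ and $\varphi_1$ on it, and that the identities $dR(\xi_j)=0$ and $y_j=-\theta_1(\xi_j)/\kappa_j$ hold on it for $j\in I$. These $y_j$ are then $T^I$-invariant on $V_I$.

Put $U_j=\{y_j>1-e\}$. Choose $e>0$ so small that
$$\bigcap_{j\in I}U_j\subset V_I\ \text{ for all }I,\qquad a_2(1-e/2)\ge\frac{a_1+a_2}2.$$

### Step 3. Inflation

Choose $B_1$ such that $\max_jy_j>1-e/2$ on $\{\varphi_1\ge B_1\}$. Let $g$ be a smooth nondecreasing function of $\varphi_1$ that equals $a_0$ for $\varphi_1\le B_1$ and equals $1$ for large $\varphi_1$. Its derivative $g'$ can be made uniformly as small as we wish. Put
$$\omega_2=d(g\theta_1)=g\omega_1+g'\,d\varphi_1\wedge\theta_1.$$
Near $D$ we have $g=1$ and $\omega_2=\omega_1$, so both extend smoothly to $M$.

We have $(d\varphi_1\wedge d^c\varphi_1)(v,Jv)=d\varphi_1(v)^2+d\varphi_1(Jv)^2$. Since $\theta_1-d^c\varphi_1$ is bounded, completing squares gives $(d\varphi_1\wedge\theta_1)(v,Jv)\ge-C|v|^2$. For small $g'$, therefore,
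$$\omega_2(v,Jv)\ge\frac{a_0}4|v|^2.\tag{10}$$

Define $\Theta(x)=Z_1^{\log g(x)}(x)$, and extend it by the identity over $D$. Since $\theta_1(Z_1)=0$, we have $\Theta^*\theta_1=g\theta_1$, and so $\Theta^*\omega_1=\omega_2$. By (10), $\Theta$ is a local diffeomorphism. It is homotopic to the identity, so it is a diffeomorphism.

Thus $\Phi=\psi\circ\Theta$ is a symplectomorphism $(M,\omega_2)\to(M,\omega)$ homotopic to the identity. By (9),
$$\Phi(\{g\le a_2\})\subset M_{a_3}.\tag{11}$$

We now work in $(M,\omega_2)$. Put $w_j=gy_j$ and $\mu_j=\kappa_j(1-w_j)$. On $V_I$, for $j\in I$, we have $\mu_j=\kappa_j+g\theta_1(\xi_j)$. So $\mu_j$ generates $\xi_j$ there, and it vanishes on $D_j$.

### Step 4. The Hamiltonian

Choose $\delta'>0$ with $2\delta'<\min(a_1-a_0,\ a_0e/2)$. Let $F:\mathbb R^m\to\mathbb R$ be the convolution of
$$w\longmapsto\max(0,w_1-a_1,\dots,w_m-a_1)$$
with an even smooth probability density supported in $[-\delta',\delta']^m$.

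The function $F$ is smooth, convex and nondecreasing in each variable. It is at least the displayed maximum, is at most $1$ on $[0,1]^m$, and vanishes at $(a_0,\dots,a_0)$. The variable $w_j$ can be omitted from its definition wherever
$$w_j+2\delta'<\max(a_1,w_1,\dots,w_m).\tag{12}$$

Define functions on $M$ by
$$H=\lambda F(w_1,\dots,w_m),\qquad k_j=\frac{\lambda}{\kappa_j}\,\partial_jF(w_1,\dots,w_m)\ge0.$$
Then $0\le H\le\lambda$. On $\{g\ge a_2\}$ we have $\max_jw_j\ge(a_1+a_2)/2$, so $H\ge N$ there. By (11), the Hamiltonian $H'=H\circ\Phi^{-1}$ has the first two properties in (7).

Inequality (12) holds at every point outside $U_j$. Indeed, if $g=a_0$ at such a point, then $w_j\le a_0$. Otherwise
$$\max_iw_i>g(1-e/2)\ge w_j+a_0e/2.$$
Thus $k_j$ is supported in $U_j$, and
$$X_H=-\sum_jk_j\xi_j,\qquad\iota_{X_H}R^*\sigma_l=0.\tag{13}$$

Convexity gives $F(w)\le\sum_j\partial_jF(w)(w_j-a_0)$. Since $(1-a_0)\kappa<\tau$, it follows that
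$$H+\sum_jk_j\mu_j\le(1-a_0)\sum_j\kappa_jk_j\le\tau\sum_jk_j.\tag{14}$$

### Step 5. The periodic orbits

**Claim.** *Every one-periodic orbit $x$ of $H$ has a cap $v$ such that*
$$\int v^*R^*\sigma_l=0\ \text{ for all }l,\qquad\mathcal A_H(x,v)\le\frac\tau2\,\Delta(x,v).\tag{15}$$

*Proof.* Let $I=\{j:x(0)\in U_j\}$. If $I$ is empty, then (14) shows that $H$ vanishes near $x(0)$, and the constant cap works.

Otherwise $x(0)\in V_I$. Its $T^I$-orbit stays in $\bigcap_{j\in I}U_j$. This orbit meets no $U_i$ with $i\notin I$, because $y_i$ is $T^I$-invariant on $V_{I\cup\{i\}}$. Near this orbit, $H$ is therefore a function of the $\mu_j$ with $j\in I$.

Consequently the $k_j$ are constant along $x$, and
$$x(t)=\exp(tY)\,x(0),\qquad Y=-\sum_{j\in I}k_j(x(0))\,\xi_j.$$
The loop $x$ lies in the fibre of $V_I$ over some point $p\in D_I$. Cap it by the cone $v(r,t)=r\cdot x(t)$, $0\le r\le1$. Since the action on the fibre is linear, $\partial_tv=Y$.

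As $dR(Y)=0$, the first assertion follows. Also $\omega_2(\partial_rv,Y)=-\sum k_j(x(0))\,d\mu_j(\partial_rv)$, and $\mu_j(p)=0$ for $j\in I$. Hence
$$\mathcal A_H(x,v)=\Big(H+\sum k_j\mu_j\Big)(x(0)).\tag{16}$$

The linearized flow along $x$ is
$$d(\exp tY)\circ(1+tS),\qquad S=-\sum_{j\in I}\xi_j\otimes dk_j.$$
The fields $\xi_j$ and the functions $k_j$ are $T^I$-invariant near the orbit. So $S^2=0$, and $S$ commutes with $d(\exp Y)$. Scaling $S$ to zero therefore leaves the eigenvalues at $t=1$ unchanged.

Next move through the loops $v(r,\cdot)$ to $r=0$. The eigenvalues again stay constant, because $\exp Y$ is a fibrewise rotation through constant angles. At $p$, the path is $e^{-2\pi ik_jt}$ on the $j$th normal summand and the identity on $T_pD_I$. Thus
$$\Delta(x,v)=2\sum_jk_j(x(0)).$$
Together with (14) and (16), this proves the claim. ∎

### Step 6. Conclusion

By (8) and (10), each form $\omega_2+R^*\sigma_l/\epsilon_0$ tames $J$. Its class $[\omega]+[\sigma_l]/\epsilon_0$ is rational. By (13), Lemma 2.1 applies in $(M,\omega_2)$ to $H$ and the forms $R^*\sigma_l/\epsilon_0$.

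Write the resulting capped orbit as $\bar x=(x,v\#A)$, with $v$ as in (15). Since $c(\alpha,H)\ge0$ and $\max H\le\lambda$, the lemma gives
$$\frac{\sigma_l(A)}{\epsilon_0}\ge\mathcal A_H(\bar x)-\max H-\eta\ge-\lambda-2\eta.$$
Taking the convex combination from Step 1, we obtain
$$\omega(A)-\tau c_1(A)\ge-\epsilon_0(\lambda+2\eta).$$
Therefore
$$\begin{aligned}c(\alpha,H)-\eta&\le\mathcal A_H(x,v)-\omega(A)\\&\le\frac\tau2\Delta(x,v)-\omega(A)\\&=\frac\tau2\Delta(\bar x)+\tau c_1(A)-\omega(A)\\&\le\frac\tau2(d+\eta)+\epsilon_0(\lambda+2\eta).\end{aligned}$$
Let $\eta\to0$ and transport the inequality by $\Phi$. This proves (7), and hence Theorem C. ∎

## 5. Proofs of Theorem B and the Corollary

*Proof of Theorem B.* The given data form a polarization for the integrable complex structure. We have
$$[\omega]-\kappa c_1(X)=\kappa\Big[K_X+\sum(\kappa_i/\kappa)D_i\Big].$$
A nef real divisor class is a limit of Kähler classes, so it is $J$-nef. Apply Theorem C with $\tau=\kappa$ and $d=2n$. ∎

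*Proof of the Corollary.* Apply (1) to $kG$, divide by $k$, and let $k\to\infty$. This gives $\zeta(G)\le\max_LG$. For any nonzero idempotent $\mathsf e$, the triangle inequality gives $c(\mathsf e,kG)\le c(\mathsf e,0)+c([M],kG)$. This proves the first assertion.

Superheavy sets are heavy and meet every heavy set, and both properties are preserved by symplectomorphisms [EP, FOOO]. Lagrangians with nonzero Floer cohomology, in the sense and with the coefficients of [FOOO, Theorem 1.6], are heavy. This proves the second assertion.

By [MSV], a compact set is heavy exactly when its relative symplectic cohomology over the Novikov field is nonzero. So this cohomology is nonzero for $L$, which implies stable non-displaceability [TV]. It vanishes for every compact set disjoint from $L$, which is the definition of $SH$-fullness.

For the last assertion, add the inequalities (1) for $G_t$ and for $-G_{1-t}$. The second Hamiltonian generates the inverse element of the universal cover of $\mathrm{Ham}(M,\omega)$. ∎

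## 6. Proof of Theorem A

We construct polarizations whose skeleta are isotropic, whose weights tend to zero, and whose almost complex structures converge in $C^0$. The use of several hypersurfaces for an irrational class is due to Opshtein [Op]. The argument for the Weinstein property adapts Giroux's [Gi].

### Line bundles

Fix a compatible almost complex structure $J_0$, with metric $g_0$. Choose integral classes $e_1,\dots,e_m$ that span $H^2(M;\mathbb R)$ and sum to zero. Represent them by closed forms $\beta_i$ with $\sum\beta_i=0$.

By Dirichlet's theorem, there is a sequence of integers $t\to\infty$ and integral classes $b_t$ such that $t[\omega]-b_t\to0$. Write
$$t[\omega]-b_t=\sum u_ie_i,\qquad\sum u_i=0,\qquad u_i\to0,$$
and put $\nu_i=1/m+u_i$. These weights are positive for large $t$. If $[\omega]$ is integral, we can instead take $m=1$, $\beta_1=0$, $u_1=0$, and all large integers $t$.

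The forms
$$\Omega_i=t\omega+\beta_i-\sum_lu_l\beta_l$$
have integral classes. They satisfy $\sum\nu_i\Omega_i=t\omega$, and $\Omega_i-t\omega$ is bounded in every $C^r$ norm. Let $E_i$ be a Hermitian line bundle with a connection of curvature $-2\pi i\Omega_i$. The bundles $\bigoplus E_i$ form an asymptotically very ample, locally splittable sequence in the sense of [Au, §2].

### Sections

In the rest of this section, norms refer to $tg_0$, and constants do not depend on $t$.

A sequence of sections is *asymptotically holomorphic* if the sections and their covariant derivatives are uniformly bounded, while $\bar\partial s$ and its derivatives are $O(t^{-1/2})$. A sequence is *uniformly transverse to zero* if there is $\eta>0$ such that, wherever the section has norm at most $\eta$, its derivative has a right inverse of norm at most $1/\eta$.

We use Auroux's theorem [Au, Theorem 1.1]. Given a sequence of bundles as above, and asymptotically holomorphic finite Whitney quasi-stratifications of their holomorphic jet bundles, it provides asymptotically holomorphic sections whose jets are uniformly transverse to the strata.

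Write $(z_i,p_i)_{i=1}^m$ for a holomorphic one-jet, and take the strata
$$S_I=\{z_i=0\text{ for }i\in I\}\quad(I\ne\emptyset),\qquad S=\Big\{\text{all }z_i\ne0,\ \sum p_i/z_i=0\Big\}.$$
These are complex submanifolds invariant under $GL_n(\mathbb C)\times(\mathbb C^*)^m$, and each $S_I$ is closed.

Consider a point of $\overline S\setminus S$, and put $I=\{i:z_i=0\}$. The covectors $p_i$ with $i\in I$ are linearly dependent there, as one sees by multiplying the equation of $S$ by $\min|z_i|$ and passing to a limit. So no holomorphic jet through this point is transverse to $S_I$. This is the boundary condition in the definition of a Whitney quasi-stratification [Au, §3.2]. The quasi-stratification is asymptotically holomorphic by [Au, Proposition 3.1].

We obtain asymptotically holomorphic sections $s_i$ of $E_i$ such that:

**(T1)** Each $(s_i)_{i\in I}$ is uniformly transverse to zero.

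**(T2)** For each fixed $c_0>0$, the form $\sum\partial s_i/s_i$ is uniformly transverse to zero on $\{\min|s_i|\ge c_0\}$.

Put
$$\kappa_i=\frac{\nu_i}t,\qquad\theta=-\frac1{2\pi}\sum\kappa_i\operatorname{Im}\frac{\nabla s_i}{s_i},\qquad\phi=-\frac1{2\pi}\sum\nu_i\log|s_i|.$$
Then $d\theta=\omega$, condition (P2) holds, and $\kappa\le1/t$.

### The Weinstein property

Here $d^c$ refers to $J_0$. Put $\varsigma=\min|s_i|$. Asymptotic holomorphicity and (T1) give
$$|t\theta-d^c\phi|\le\frac{Ct^{-1/2}}{\varsigma},\qquad|d\phi|\ge\frac c\varsigma-C.$$
For the second inequality, apply (T1) to the indices with $|s_i|\le\eta/\sqrt m$; the remaining terms of $d\phi$ are bounded. So, for a small fixed $c_0$ and large $t$, on $\{\varsigma\le2c_0\}$ we have $|d\phi|\ge1$ and
$$|t\theta-d^c\phi|\le\tfrac12|d\phi|.\tag{17}$$

On $\{\varsigma\ge c_0\}$, the derivatives of $\phi$ are uniformly bounded, and $t\theta-d^c\phi$ is $O(t^{-1/2})$ in $C^1$. Since $\nu_i\to1/m$, condition (T2) shows that $d\phi$ is uniformly transverse to zero there. By the inverse function theorem, the critical points of $\phi$ are nondegenerate and uniformly separated, and
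$$|d\phi|\ge c\,\min\big(1,\operatorname{dist}(\cdot,\operatorname{Crit}\phi)\big).$$

In disjoint balls of a fixed small radius around the critical points, subtract from $t\theta$ the differentials of cut-off linear functions, so that $t\theta$ vanishes at each critical point. This change is $O(t^{-1/2})$ in $C^1$, and it preserves $d\theta=\omega$ and (P2). Now $t\theta-d^c\phi$ vanishes on $\operatorname{Crit}\phi$, so (17) holds everywhere for large $t$.

Equivalently, $|Z-\nabla\phi|\le\frac12|\nabla\phi|$. Thus $Z$ is gradient-like for the exhausting Morse function $\phi$, which has finitely many critical points. The skeleton is the union of their stable manifolds, and these are isotropic cells [CE, Chapter 11].

### The almost complex structure

Near a point $p$, put $\mathsf A=(\nabla s_i)_{i\in I}$, where $I=\{i:s_i(p)=0\}$. By (T1), $\mathsf A$ has a smooth right inverse $\mathsf Q$ near $p$ with uniformly bounded norm. The endomorphism
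$$\mathsf B=J_0+\mathsf Q(i\mathsf A-\mathsf AJ_0)$$
satisfies $\mathsf A\mathsf B=i\mathsf A$ and $|\mathsf B-J_0|=O(t^{-1/2})$. If $I$ is empty, take $\mathsf B=J_0$.

A partition of unity gives a global endomorphism $\mathsf B$ with the same bound, such that $\nabla s_j\circ\mathsf B=i\nabla s_j$ along each $D_j$. Put
$$J=\mathsf B(-\mathsf B^2)^{-1/2}.$$
This is an almost complex structure satisfying (P1), and $J\to J_0$ uniformly as $t\to\infty$.

Fix a closed form $\rho$ representing $c_1(M)$. Since $\kappa\to0$ and $J\to J_0$, both $\omega$ and $\omega-\kappa\rho$ tame $J$ for large $t$. We therefore have a polarization for which $[\omega]-\kappa c_1(M)$ is $J$-nef. Theorem C gives (1) with error $n\kappa\le n/t$. This proves Theorem A. ∎
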